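# Random walks on linear groups: return probability, isoperimetry and the Liouville property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the possible return probabilities and Følner functions of finitely generated linear groups, over any commutative ring, and of finitely generated metabelian groups. If such a group is amenable and not virtually nilpotent, the logarithm of its Følner function is comparable to $n^d$ or $n^d\log n$ for an integer $d\ge1$, and this determines the return probability. We also characterize the Liouville property of these groups algebraically. In particular, it does not depend on the generating set. This solves the stability problem for linear groups, which was open in characteristic zero.

## 1. Introduction

Let $G$ be a group with a finite symmetric generating set $S$. Write $p_{2t}$ for the probability that simple random walk is at its starting point at time $2t$, and put
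$$\text{Føl}(n)=\min\{|F| : \emptyset\ne F\subset G\text{ finite},\ |Fs\setminus F|\le |F|/n\text{ for all }s\in S\}.$$
A probability measure $\mu$ on $G$ is *non-degenerate* if its support generates $G$ as a semigroup. It is *Liouville* if every bounded $\mu$-harmonic function is constant. A *linear group* is a subgroup of $\mathrm{GL}_m(R)$ for a commutative ring $R$. We write $f\asymp g$ if $f/g$ eventually lies between two positive constants.

### Previous results

Non-amenable groups have $-\log p_{2t}\asymp t$ (Kesten). Groups of polynomial growth of degree $D$ have $p_{2t}\asymp t^{-D/2}$ (Varopoulos). Between these extremes, sharp results for linear groups were known for particular families.

- One has $-\log p_{2t}\asymp t^{1/3}$ for groups of exponential growth that are polycyclic [A], soluble of finite rank [PS4, KL], or discrete in a soluble algebraic group over a local field [T].
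- The behaviour is known for abelian-by-cyclic groups [PS3], for wreath products such as $\mathbb F_p\wr\mathbb Z^d$ and $\mathbb Z\wr\mathbb Z^d$ [PS2, E], and for free metabelian groups [SZ].
- Jacoboni [J] proved that a metabelian group has $-\log p_{2t}=O(t^{1/3})$ exactly when its Krull dimension $k$ is at most $1$. She gave further bounds in terms of $k$, and obtained the exponent $k/(k+2)$ for groups with torsion derived subgroup.
- Jacoboni and Kropholler [JK, Corollary B3] showed that a soluble linear group in characteristic zero has $-\log p_{2t}=O(t^{1/3})$ or has a section $\mathbb Z\wr\mathbb Z$.

The *stability problem* asks whether the Liouville property of simple random walk is independent of $S$. Erschler and Frisch [EF] solved it for linear groups over fields of positive characteristic. In characteristic zero, the case of Krull dimension three was left open [EF, Question 1]. Erschler, Frisch and Rychnovsky [EFR] treated the two-dimensional torsion-free Baumslag group, and reduced the general case to a conjectural "spaced polynomial property".

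### New results

Let $Q$ be a free abelian group of finite rank and $\mathfrak p$ a prime ideal of $\mathbb Z[Q]$. Let $\delta$ be the Krull dimension of $\mathbb Z[Q]/\mathfrak p$, and let $\ell$ be the transcendence degree of its fraction field over the prime field. Thus $\delta=\ell$ in positive characteristic and $\delta=\ell+1$ in characteristic zero.

Call $\mathfrak p$ *toral* if the characteristic is zero and the image of $Q$ in $(\mathbb Z[Q]/\mathfrak p)^\times$ has rank $\ell$, the least possible value. The *type* of $\mathfrak p$ is
$$\tau_{\mathfrak p}(n)=\begin{cases}n^{\delta-1}\log n&\text{if }\mathfrak p\text{ is toral},\\ n^{\delta}&\text{otherwise.}\end{cases}$$
Types are ordered by growth: $1<\log n<n<n\log n<n^2<\cdots$. For a finitely generated $\mathbb Z[Q]$-module $M$, let $\tau_M$ be the largest type of a prime in its support, with $\tau_M=1$ if $M=0$.

Every finitely generated amenable linear group has the following structure (see §4.1):

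$(*)$ $G$ has a finite-index subgroup $H$ with a nilpotent normal subgroup $N$ such that $Q=H/N\cong\mathbb Z^r$.

Finitely generated virtually metabelian groups satisfy $(*)$ with $N$ abelian.

**Theorem A.** *Let $G$ be a finitely generated amenable group that is linear or virtually metabelian, and is not virtually nilpotent. There are an integer $d\ge1$ and $\varepsilon\in\{0,1\}$ such that*
$$\log\text{Føl}(n)\asymp n^d(\log n)^{\varepsilon},\qquad -\log p_{2t}\asymp t^{\frac d{d+2}}(\log t)^{\frac{2\varepsilon}{d+2}}.$$
*The function $n^d(\log n)^\varepsilon$ is the algebraic invariant $\varphi$ defined in (2) below. If $N$ in $(*)$ is abelian, it equals $\tau_N$.*

Every pair $(d,\varepsilon)$ occurs. The theorem does not extend to all groups satisfying $(*)$, since nilpotent-by-cyclic groups realize the Følner function $\exp(n^a)$ for every real $a\ge1$ [EZ].

In the situation $(*)$, call $\mathfrak p$ a *prime of $N$* if $H$ has normal subgroups $N_2<N_1\le N$ with $[N,N_1]\le N_2$ and $N_1/N_2\cong\mathbb Z[Q]/\mathfrak p$ as modules.

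**Theorem B.** *Let $G$ be any finitely generated group satisfying $(*)$.*

1. *If some prime of $N$ has type at least $n^3$, then no non-degenerate measure of finite entropy on $G$ is Liouville.*
2. *Otherwise, every non-degenerate symmetric measure with finite second moment on $G$ is Liouville.*

Part (2) is essentially due to [EF], as is part (1) in transcendence degree at least three. The new case consists of the non-toral primes of characteristic zero and dimension three, where the answer is the one predicted in [EF]. We give a proof of the whole statement.

**Corollary C.**

1. *On a finitely generated linear group, the non-degenerate symmetric measures with finite second moment are either all Liouville or all non-Liouville.*
2. *Simple random walk on a finitely generated virtually metabelian group is non-Liouville if and only if $\text{Føl}(n)\ge\exp(\kappa n^3)$ for some $\kappa>0$ and all large $n$.*
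3. *Krull dimension and the Liouville property are quasi-isometry invariants among finitely generated metabelian groups.*

Part (2) proves a conjecture stated in [EF, §1.1] for groups of $2\times2$ matrices.

The proofs have three main ingredients. First, Mahler measure produces large dissociated sets of monomials (§2). Second, commutators are treated as functions of several independent variables, which gives Noetherian modules even when the lower central factors of $N$ are not Noetherian (§4). Third, a multiscale argument transfers entropy from a subgroup $\mathbb Z^3\le Q$ to the path of the walk (§5). We neither use nor prove the spaced polynomial conjecture.

Throughout, $C$ and $\kappa$ are positive constants that may change from line to line. We write $|q|$ for the supremum norm on $\mathbb Z^s$, and $B_n=\{q:|q|\le n\}$. Commutators are left-normed, with $[x,y]=xyx^{-1}y^{-1}$, and $\gamma_k$ denotes the lower central series. $\operatorname{Ent}$ is Shannon entropy in bits.

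## 2. Counting in modules

A finite family in an abelian group is *dissociated* if it satisfies no non-trivial relation with coefficients in $\{0,\pm1\}$. Equivalently, its subset sums are distinct.

The Mahler measure of a non-zero Laurent polynomial $f$ in $s$ variables is $\mathcal M(f)=\exp\int_{\mathbb T^s}\log|f|$. It is multiplicative and is at most the $\ell^2$-norm $\|f\|_2$ of the coefficients. By Jensen's formula, applied one variable at a time, it is at least the absolute value of the lexicographically leading coefficient.

We use the multivariable Kronecker theorem [Bo, Sm]: *if $f\in\mathbb Z[\mathbb Z^s]$ and $\mathcal M(f)=1$, then $f$ is, up to sign, a monomial times a product of cyclotomic polynomials evaluated at monomials.*

**Lemma 2.1.** *Let $f\in\mathbb Z[\mathbb Z^s]$ have $\mathcal M(f)>1$. There is $\kappa>0$ such that every finite set $B$ of monomials has a subset of size at least $\kappa|B|$ that is dissociated modulo $f$.*

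This is a uniform form of the positivity of entropy in [LSW]. The last step of the proof is in the spirit of Pisier's work on Sidon sets [P].

*Proof.* Put $\mathcal M=\mathcal M(f)$, and let $L$ be the lattice of multiples of $f$ supported in $B$. Choose an echelon basis $fg_1,\dots,fg_b$ of $L$, so that the leading monomials of the $g_i$ strictly increase. Here $b\le|B|$.

The $i$th Gram–Schmidt vector is $f\cdot(g_i+\sum_{j<i}t_jg_j)$ for some real numbers $t_j$. The second factor has a non-zero integer as its leading coefficient. Hence this vector has Mahler measure, and therefore length, at least $\mathcal M$. Consequently
$$\Big\|\sum_ik_ifg_i\Big\|_2^2\ge\mathcal M^2\sum_i(k_i+y_i)^2,$$
where $y_i\in\mathbb R$ depends only on $k_{i+1},\dots,k_b$.

For $0<x<1$ let $\vartheta(x)=\sum_{k\in\mathbb Z}x^{k^2}$. Poisson summation gives $\sum_kx^{(k+y)^2}\le\vartheta(x)$ for all real $y$. Summing successively over $k_1,k_2,\dots$, we get
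$$\sum_{v\in L}\rho^{\|v\|_2^2}\le\vartheta(\rho^{\mathcal M^2})^{|B|}\qquad(0<\rho<1).$$

Let $\mathcal D$ be the collection of subsets of $B$ that are dissociated modulo $f$. Given $T\subset B$, choose $v\in L$ with coefficients in $\{0,\pm1\}$ and with maximal support inside $T$, allowing $v=0$. By maximality, $T\setminus\operatorname{supp}v\in\mathcal D$. This set and $v$ determine $T$, and $|T|\ge\|v\|_2^2$. Hence
$$(1+\rho)^{|B|}=\sum_{T\subset B}\rho^{|T|}\le|\mathcal D|\,\vartheta(\rho^{\mathcal M^2})^{|B|}.$$

Since $\mathcal M>1$, we have $\vartheta(\rho^{\mathcal M^2})=1+o(\rho)$ as $\rho\to0$. Fixing a small $\rho$ gives $|\mathcal D|\ge2^{\gamma|B|}$, with $\gamma>0$ independent of $B$. Choose $\kappa<1/2$ with binary entropy less than $\gamma$. A non-empty $B$ has fewer than $2^{\gamma|B|}$ subsets of size at most $\kappa|B|$, so some member of $\mathcal D$ is larger. ∎

Call a subgroup $\Lambda\le\mathbb Z^s$ *Sidon for $\mathfrak p$* if, for some $\kappa>0$, every finite $B\subset\Lambda$ has a subset of size at least $\kappa|B|$ that is dissociated modulo $\mathfrak p$.

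**Corollary 2.2.** *Every prime $\mathfrak p$ has a Sidon subgroup of rank $\ell$. A non-toral prime of characteristic zero has one of rank $\ell+1$.*

*Proof.* Among the standard generators of $\mathbb Z^s$, choose $x_1,\dots,x_\ell$ forming a transcendence basis modulo $\mathfrak p$. Their Laurent monomials are linearly independent over the prime field. This proves the first claim.

For the second, choose a further generator $x_0$ such that $\Lambda=\langle x_0,\dots,x_\ell\rangle$ embeds in the units modulo $\mathfrak p$. The prime $\mathfrak p\cap\mathbb Z[\Lambda]$ has height one, so it is generated by an irreducible polynomial $f$. If $\mathcal M(f)=1$, a non-trivial element of $\Lambda$ would be a root of unity modulo $\mathfrak p$. Hence $\mathcal M(f)>1$, and Lemma 2.1 applies. ∎

For a finite subset $Z$ of a $\mathbb Z[\mathbb Z^s]$-module, let $Z[n,L]$ be the set of sums of at most $L$ terms $\pm a\cdot z$, with $a\in B_n$ and $z\in Z$.

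**Proposition 2.3.** *Let $M\neq0$ be a finitely generated module over $A=\mathbb Z[\mathbb Z^s]$.*

1. *For every finite $Z\subset M$ and every $b\ge1$, we have $\log|Z[n,n^b]|=O(\tau_M(n))$.*
2. *There are $z\in M$ and $\kappa>0$ such that, for large $n$, there is a dissociated family of at least $\kappa\tau_M(n)$ elements $j(a\cdot z)$, with $1\le j\le n$ and $a\in B_n$. In particular, $\log|\{z\}[n,n^b]|\asymp\tau_M(n)$ for large fixed $b$.*

*Proof.* (2) If $\mathfrak p\subsetneq\mathfrak q$, then $\tau_{\mathfrak q}<\tau_{\mathfrak p}$. So $\tau_M=\tau_{\mathfrak p}$ for a minimal prime $\mathfrak p$ of the support. Such a prime is associated, so $Az\cong A/\mathfrak p$ for some $z\in M$.

If $\mathfrak p$ is not toral, apply Corollary 2.2 to the set $\Lambda\cap B_n$, where $\Lambda$ is Sidon of rank $\delta$. If $\mathfrak p$ is toral, use the elements $2^i(a\cdot z)$ with $2^i\le n$ and $a\in\langle x_1,\dots,x_\ell\rangle\cap B_n$. The last assertion follows by taking subset sums and using (1).

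(1) By primary decomposition, $M$ embeds in a finite sum of coprimary quotients. So we may assume that $\mathfrak p^wM=0$ for some $w$, and that elements outside $\mathfrak p$ act injectively.

Choose $x_1,\dots,x_\ell$ as above. Put $A_0=\mathbb Z[x_1,\dots,x_\ell]$ and $U=A_0\setminus\mathfrak p$. The domain $U^{-1}(A/\mathfrak p)$ is a finitely generated algebraic extension of the fraction field of $A_0/(A_0\cap\mathfrak p)$, so it is finite over that field. Filtering by powers of $\mathfrak p$ shows that $U^{-1}M$ is finitely generated over $U^{-1}A_0$.

Take generators $z_j\in M$ that include $Z$. There is $f\in U$ such that $fx^{\pm1}z_j\in\sum_iA_0z_i$ for all $j$ and all standard generators $x$ of $\mathbb Z^s$. By iteration, every element of $f^{sn}Z[n,n^b]$ has the form $\sum_iP_iz_i$, where $P_i\in A_0$ has degree $O(n)$ and coefficients of size $\exp(O(n))$. Multiplication by $f$ is injective, so
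$$\log|Z[n,n^b]|=O(n^{\ell+1}).$$
In characteristic $p$, the coefficients matter only modulo $p^w$, and the bound improves to $O(n^\ell)$.

It remains to treat toral $\mathfrak p$. Let $\Lambda=\langle x_1,\dots,x_\ell\rangle$, and let $u_1,\dots,u_{s-\ell}$ be a basis of the kernel of $\mathbb Z^s\to(A/\mathfrak p)^\times$. Together, $\Lambda$ and this kernel span a subgroup of finite index. Since $u_i-1\in\mathfrak p$, on $M$ we have
$$u_i^j=\sum_{k<w}\binom jk(u_i-1)^k\qquad(j\in\mathbb Z).$$
So there is a fixed finite set $Z'$ such that every element of $Z[n,n^b]$ is a combination of the elements $a\cdot z'$, with $a\in\Lambda\cap B_{Cn}$ and $z'\in Z'$, whose integer coefficients have size at most $n^C$. This gives the bound $O(n^\ell\log n)$. ∎

## 3. An isoperimetric inequality

The following is a version, for dissociated families in abelian sections, of inequalities for direct sums due to Gromov, Saloff-Coste–Zheng and Erschler–Zheng (see [EZ, Corollary 1.2]).

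**Lemma 3.1.** *Let $D\le\Gamma$ be groups and $\pi$ a homomorphism from $D$ to an abelian group. Suppose $w_1,\dots,w_b\in D$ have dissociated images. Then every finite non-empty $F\subset\Gamma$ satisfies*
$$\log_2|F|\ge\sum_{i=1}^b\frac{|F\cap Fw_i|}{|F|}.$$

*Proof.* Take independently a uniform $X_0\in F$, fair signs $s_i$, and fair bits $\beta_i$. Put $e_i=\beta_i$ if $X_{i-1}w_i^{s_i}\in F$, and $e_i=0$ otherwise. Set $X_i=X_{i-1}w_i^{e_is_i}$.

Each transition kernel is symmetric, so every $X_i$ is uniform on $F$. Given $X_0$ and $s=(s_i)$, the point $X_b$ determines $\sum_ie_is_i\pi(w_i)$, and hence determines all the $e_i$. Therefore
$$\log_2|F|\ge\sum_i\operatorname{Ent}(e_i\mid X_0,s,e_1,\dots,e_{i-1})=\sum_i\mathbb P(X_{i-1}w_i^{s_i}\in F).$$
The $i$th probability equals $|F\cap Fw_i|/|F|$. ∎

## 4. Proof of Theorem A

### 4.1. Reduction

Up to constant factors in their arguments and values, $\text{Føl}$ and $p_{2t}$ are unchanged by a change of generators or passage to a finite-index subgroup. For $p_{2t}$ this is [PS1], which also allows any non-degenerate symmetric measure of finite support. So it suffices to study a convenient walk on a subgroup $H$ as in $(*)$.

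In the *metabelian case*, take $N$ abelian and put $c=1$.

In the *linear case*, we may assume that $R$ is finitely generated. A primary decomposition of zero, followed by localization, embeds $R$ in a finite product of Artinian local rings. So we may instead assume that $R$ is Artinian. Then $R=R'\times R''$, where $R'$ is killed by a positive integer and $R''$ is a $\mathbb Q$-algebra.

By the Tits alternative and the Lie–Kolchin–Mal'cev theorem, some finite-index subgroup $H$ is triangularizable over the algebraic closure of each residue field. Let $N$ be the common kernel of the diagonal characters. After shrinking $H$, the quotient $H/N$ is free abelian.

The $R$-span $\mathfrak n$ of $\{v-1:v\in N\}$ is closed under multiplication. The elements of $\mathfrak n^m$ have entries in the nilradical of $R$, which is nilpotent. Thus, for some $c\ge1$,
$$N\subset1+\mathfrak n,\qquad\mathfrak n^{c+1}=0.\tag{1}$$
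In both cases, $N$ is nilpotent of class at most $c$.

### 4.2. The invariant

Let $t_1,\dots,t_r\in H$ lift a basis of $Q=\mathbb Z^r$, and put $\sigma(q)=t_1^{q_1}\cdots t_r^{q_r}$. Choose a finite symmetric set $Y\subset N$, containing all $[t_j^{\pm1},t_i^{\pm1}]$, such that $S=\{t_i^{\pm1}\}\cup Y$ generates $H$. For $y\in Y$ and $q\in Q$, put
$$y(q)=\sigma(q)\,y\,\sigma(q)^{-1}.$$
Let $\Sigma(n,L)$ be the set of products of at most $L$ elements $y(q)$ with $y\in Y$ and $q\in B_n$. Let $\Omega(n,L)$ be the set of values of words in $S$, of length at most $L$, all of whose prefixes project into $B_n$.

**Lemma 4.1.** *We have $\Omega(n,L)\subset\Sigma(n,(rn+1)L)\,\sigma(B_n)$. In particular, the $y(q)$ generate $N$.*

*Proof.* Read the word one letter at a time. For $y\in Y$, we have $\sigma(q)y=y(q)\sigma(q)$.

For $s=t_i^{\pm1}$, move $s$ leftwards in $\sigma(q)s$ past each letter $t=t_j^{\pm1}$ with $j>i$, using
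$$uts=(u[t,s]u^{-1})\,ust.$$
Each prefix $u$ that occurs is $\sigma(q')$ for some $q'$ with $|q'|\le|q|$. At most $rn$ moves are needed. ∎

For $1\le k\le c$, consider the group of all functions $Q^k\to N$ under pointwise multiplication. The group $Q^k$ acts on it by translation. Define
$$y^{(i)}(q_1,\dots,q_k)=y(q_i)\qquad(y\in Y,\ 1\le i\le k),$$
and let $D_k$ be the subgroup generated by all translates of these functions.

Let $M_k$ be the $\mathbb Z[Q^k]$-submodule of $\gamma_kD_k/\gamma_{k+1}D_k$ generated by the classes of the finitely many commutators
$$[y_1^{(1)},\dots,y_k^{(k)}]\qquad(y_i\in Y).$$
Our invariant is
$$\varphi=\max_{1\le k\le c}\tau_{M_k}.\tag{2}$$
In the metabelian case, $D_1$ consists of the functions $q\mapsto q\cdot v$ with $v\in N$. Evaluation at $0$ identifies $M_1$ with $N$, so $\varphi=\tau_N$.

### 4.3. Følner sets are large

**Lemma 4.2.** *For each $k\le c$, there is a finite set $E\subset Q^k$ such that restriction $D_k\to N^E$ is injective.*

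*Proof.* In the metabelian case, take $E=\{0\}$.

In the linear case, note that $t_i^{j+a}=t_i^jt_i^a$. So the entries of any translate of $q\mapsto y(q)$ are polynomials over $R$, of degree at most $2r$, in the entries of the matrices $t_i^{\pm q_i}$.

An element of $D_k$ is a product $\prod_j(1+\nu_j)$, where each factor is a translate of some $y^{(i)}$. By (1), only terms with at most $c$ factors $\nu_j$ survive in its expansion. Thus the entries of all elements of $D_k$ are polynomials of degree at most $2rc$ in a fixed finite collection of functions $Q^k\to R$.

These polynomial functions form an $R$-module of finite length. Choose a finite set $E$ for which the submodule of functions vanishing on $E$ is minimal. That submodule is zero, since otherwise adding a point to $E$ would make it smaller. ∎

**Proposition 4.3.** *If $\varphi\ge n$, then $\log\text{Føl}(n)\ge\kappa\varphi(n)$ for large $n$.*

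*Proof.* Choose $k$ with $\tau_{M_k}=\varphi$. Take $z\in M_k$ and the dissociated family of elements $j(a\cdot z)$ from Proposition 2.3(2).

The element $z$ is a fixed signed sum of classes of commutators $[u_1,\dots,u_k]$, where each $u_i$ is a translate of some $y^{(i)}$. Modulo $\gamma_{k+1}D_k$, the $j$th power of such a commutator equals $[u_1^j,u_2,\dots,u_k]$. Moreover, $y(q)^j=\sigma(q)y^j\sigma(q)^{-1}$ has word length at most $2r|q|+j$. So each member of the family has a representative $w\in\gamma_kD_k$ whose values on $E$ have word length at most $Cn$.

By Lemma 4.2, we may regard $\gamma_kD_k$ as a subgroup of $H^E$. Suppose $F\subset H$ satisfies $|Fs\setminus F|\le|F|/(2C|E|n)$ for all $s\in S$. The function $g\mapsto|Fg\setminus F|$ is subadditive, so each representative $w$ satisfies
$$|F^E\cap F^Ew|\ge\tfrac12|F^E|.$$
Lemma 3.1 gives $|E|\log_2|F|\ge\kappa\varphi(n)/2$. Rescaling $n$ changes $\varphi$ by a bounded factor, which finishes the proof. ∎

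### 4.4. Confined words have few values

**Proposition 4.4.** *For each fixed $b$, we have $\log|\Sigma(n,n^b)|=O(\varphi(n))$.*

*Proof.* In the metabelian case, this is Proposition 2.3(1).

In the linear case, it suffices to count the images over $R'$ and $R''$ separately. Projecting the functions $y(\cdot)$ to one factor replaces each $M_k$ by a quotient, and so cannot increase $\varphi$. We may therefore assume that $R$ is one of the two factors.

**Case 1: $R$ is killed by a positive integer.** By (1), $N$ has finite exponent. So the nilpotent group $P_n=\langle y(q):y\in Y,\ q\in B_n\rangle$ is finite. We bound its order.

Fix $k$. Let $W$ be the free $\mathbb Z[Q^k]$-module on $Y^k$, and let $I$ be the kernel of the natural map $W\to M_k$. Let $W(n)\le W$ be the subgroup generated by the translates of the basis by elements of $B_n$. Similarly, let $D_k(n)\le D_k$ be generated by the translates of the $y^{(i)}$ by elements of $B_n$. Taking commutators defines homomorphisms
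$$\theta_n:W(n)\longrightarrow\gamma_kD_k(n)/\gamma_{k+1}D_k(n),$$
which are compatible with inclusions and translations.

We claim that, for some $n_0$,
$$\theta_{n+n_0}(I\cap W(n))=0\qquad\text{for all }n.\tag{3}$$
Let $\mathbb ZB_n$ be the span of $B_n$ in $\mathbb Z[Q^k]$. The graded ring $\bigoplus_n\mathbb ZB_n$ is generated by finitely many elements of degree one, so it is Noetherian. The module $\bigoplus_nW(n)$ is finitely generated over it, and hence so is $\bigoplus_n(I\cap W(n))$.

Thus there are finitely many $\rho_j\in I$ such that, for every $n$, each element of $I\cap W(n)$ is an integer combination of translates $a\cdot\rho_j$ with $a\in B_n$. Since $\gamma_{k+1}D_k=\bigcup_n\gamma_{k+1}D_k(n)$, we can choose $n_0$ with $\rho_j\in W(n_0)$ and $\theta_{n_0}(\rho_j)=0$ for all $j$. This proves (3).

Now evaluate at $0$. The commutators $[y_1(a_1),\dots,y_k(a_k)]$ with $|a_i|\le n$ generate $\gamma_kP_n$ modulo $\gamma_{k+1}P_n$. By (3), the image of $\gamma_kP_n$ in $P_{n+n_0}/\gamma_{k+1}P_{n+n_0}$ is therefore a quotient of $W(n)/(I\cap W(n))$.

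This last group is the subgroup of $M_k$ spanned by the $B_n$-translates of its generating set $Z$. Since $M_k$ has finite exponent, it lies in $Z[n,Cn^{rk}]$. Proposition 2.3(1) gives
$$\log|\gamma_kP_n|\le C\tau_{M_k}(n)+\log|\gamma_{k+1}P_{n+n_0}|.$$
Applying this for $k=1,\dots,c$ yields $\log|P_n|=O(\varphi(n))$.

**Case 2: $R$ is a $\mathbb Q$-algebra.** The logarithm is a bijection $1+\mathfrak n\to\mathfrak n$. Let $L_k$ be the $\mathbb Z[Q^k]$-module of functions $Q^k\to\mathfrak n$ generated by the Lie brackets
$$[\log y_1^{(1)},\dots,\log y_k^{(k)}]\qquad(y_i\in Y).$$
Put $\psi=\max_{k\le c}\tau_{L_k}$.

By the Baker–Campbell–Hausdorff formula in Dynkin's form, there is a positive integer $w$, depending only on $c$, such that $w\log(v_1\cdots v_L)$ is a sum of $O(L^c)$ terms $\pm[\log v_{i_1},\dots,\log v_{i_k}]$ with $k\le c$. When the $v_i$ are of the form $y(q)$ with $q\in B_n$, each bracket is the value at $0$ of a $B_n$-translate of a generator of $L_k$. So Proposition 2.3(1) gives $\log|\Sigma(n,n^b)|=O(\psi(n))$.

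It remains to prove $\psi\le\varphi$. We may assume $\psi>1$. Let $k$ be the largest index with $\tau_{L_k}=\psi$. Let $\psi'<\psi$ be the maximum of $1$ and the $\tau_{L_j}$ with $k<j\le c$.

Let $\mathfrak d$ be the rational Lie algebra of functions on $Q^k$ generated by the translates of the $\log y^{(i)}$. The logarithm induces a module homomorphism
$$\gamma_kD_k/\gamma_{k+1}D_k\longrightarrow\gamma_k\mathfrak d/\gamma_{k+1}\mathfrak d$$
that takes group commutators to Lie brackets. Hence $M_k$ maps onto $L_k/L'$, where $L'=L_k\cap\gamma_{k+1}\mathfrak d$. The support of $L_k$ is the union of the supports of $L'$ and $L_k/L'$. So it suffices to show that $\tau_{L'}\le\psi'$.

Let $z\in L'$. A positive integer multiple of $z$ is a finite signed sum of brackets, of lengths $j$ with $k<j\le c$, in the generators of $\mathfrak d$. Each such bracket is the pullback of an element of $L_j$ along a map
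$$Q^k\to Q^j,\qquad(q_1,\dots,q_k)\mapsto(q_{i_1},\dots,q_{i_j}).$$
This map is a homomorphism and does not increase norms. As $L'$ is torsion-free, Proposition 2.3(1) for the $L_j$ gives $\log|\{z\}[n,n^b]|=O(\psi'(n))$ for every $b$. The module $L'$ is finitely generated, so Proposition 2.3(2) now gives $\tau_{L'}\le\psi'$. ∎

### 4.5. Conclusion

By Lemma 4.1 and Proposition 4.4, for each fixed $b$,
$$\log|\Omega(n,n^b)|=O(\varphi(n)+\log n).\tag{4}$$
The set $\Omega(n,n)$ is the ball of radius $n$. If $\varphi\le\log n$, then $H$ has polynomial growth and is virtually nilpotent, contrary to hypothesis. So $\varphi(n)=n^d(\log n)^\varepsilon$ with $d\ge1$.

The remaining steps are the classical confinement and Nash arguments. Let $\mu$ be the average of $\delta_1$ and the uniform measure on $S$. From now on, $p_{2t}$ refers to $\mu$. Its Markov operator $P$ satisfies $0\le P\le1$. Put
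$$\mathcal E(f)=\langle(1-P)f,f\rangle,\qquad\lambda(\Omega)=\min_{\operatorname{supp}f\subset\Omega}\mathcal E(f)/\|f\|_2^2.$$
Cheeger's inequality says that every finite non-empty $\Omega$ contains a non-empty set $F$ with
$$\max_{s\in S}|Fs\setminus F|/|F|\le C\sqrt{\lambda(\Omega)}.\tag{5}$$

Take $n$ large, $t=\lceil n^2\varphi(n)\rceil$ and $\Omega=\Omega(n,t)$. By (4), $\log|\Omega|\le C\varphi(n)$.

Consider the projected walk on $Q$, killed on leaving $B_n$. The function $\prod_i\cos(\pi q_i/(2n+2))$ is a positive eigenfunction, maximal at $0$, with eigenvalue at least $\cos(\pi/(2n+2))$. So the walk on $H$ stays in $\Omega$ up to time $t$ with probability at least $\exp(-C\varphi(n))$. By Cauchy–Schwarz,
$$p_{2t}=\|\mu^{*t}\|_2^2\ge\mu^{*t}(\Omega)^2/|\Omega|\ge\exp(-C\varphi(n)).$$

The probability of staying in $\Omega$ is also at most $|\Omega|^{1/2}(1-\lambda(\Omega))^t$. Hence $\lambda(\Omega)\le C/n^2$. By (5) and rescaling, $\log\text{Føl}(n)\le C\varphi(n)$. Together with Proposition 4.3, this gives $\log\text{Føl}\asymp\varphi$.

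Conversely, Proposition 4.3 and (5) show that $\lambda(\Omega')\ge\kappa/n^2$ whenever $|\Omega'|\le V:=\exp(\kappa\varphi(n))$. Let $f=\mu^{*j}$ and $g=(f-1/V)_+$. Then
$$|\operatorname{supp}g|\le V,\qquad\|g\|_2^2\ge\|f\|_2^2-2/V,\qquad\mathcal E(g)\le\mathcal E(f).$$
It follows that
$$p_{2j}-p_{2j+2}=\langle(1-P^2)f,f\rangle\ge\mathcal E(f)\ge\frac{\kappa}{n^2}\Big(p_{2j}-\frac2V\Big).$$
Iterating gives $p_{2t}\le2/V+(1-\kappa/n^2)^t\le3\exp(-\kappa\varphi(n))$.

Thus $-\log p_{2t}\asymp\varphi(n)$ for $t=\lceil n^2\varphi(n)\rceil$. Since $p_{2t}$ is monotone in $t$, solving for $n$ proves Theorem A. ∎

## 5. Proof of Theorem B

### 5.1. Preliminaries

We use the following standard facts [F, KV].

- A measure $\mu$ of finite entropy is Liouville if and only if $\operatorname{Ent}(\mu^{*t})=o(t)$.
- Non-degenerate measures on abelian groups are Liouville. On non-amenable groups they never are.
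- Replacing $\mu$ by a convolution power of $(\delta_1+\mu)/2$ does not change the bounded harmonic functions.
- Let $\mu$ be non-degenerate and let $H$ have finite index. The law of the first return of the walk to $H$ is non-degenerate on $H$, and is Liouville exactly when $\mu$ is. It inherits symmetry, finite entropy and finite second moment. (The last two follow from Wald's identities, since the return time has exponential tails.)

So we may assume $G=H$.

Both parts use the following construction in a suitable quotient of $H$. It is the "restriction entropy" idea of [EF]. Suppose that $z$ is central in $N$ and has prime annihilator $\mathfrak p\subset\mathbb Z[Q]$. By the third fact, we may assume that $\mu$ charges $1$ and $z$. Write
$$\mu=\alpha\,\frac{\delta_1+\delta_z}2+(1-\alpha)\mu_0,\qquad0<\alpha<1.$$
Thus each step of the walk $(X_i)$ is *marked* with probability $\alpha$, and a marked step equals $z^{\beta_i}$ for an independent fair bit $\beta_i$.

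Let $q_i\in Q$ be the projection of $X_i$, and let $R_t$ be the multiset $\{q_i:i\le t\text{ marked}\}$. Let $\mathcal G$ be the σ-algebra generated by the marks and the unmarked increments. Then
$$X_t=\zeta_tX_t^0,\qquad\zeta_t=\sum_{i\le t\text{ marked}}\beta_i\,(q_i\cdot z),$$
where $X_t^0$ and $R_t$ are $\mathcal G$-measurable.

For a finite multiset $B$ in $Q$, define
$$h(B)=\operatorname{Ent}\Big(\sum_{q\in B}\beta_q\,(q\cdot z)\Big),$$
using an independent fair bit for each occurrence. Then
$$\operatorname{Ent}(X_t)\ge\operatorname{Ent}(X_t\mid\mathcal G)=\mathbb E\,h(R_t).\tag{6}$$

The function $h$ is translation invariant, increasing and subadditive, and $h(B)\le|B|$. Write $\sqcup$ for union with multiplicity, and put $h(B\mid B')=h(B\sqcup B')-h(B')$. This quantity decreases as $B'$ increases. Indeed, for independent variables $a,b,b'$ in an abelian group, data processing gives the inequality of mutual informations $I(a;a+b+b')\le I(a;a+b)$.

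For an infinite multiset $\mathsf E$, define $h(B\mid\mathsf E)$ as the infimum over finite submultisets. Passing to the limit gives the chain rule
$$h(B\sqcup B'\mid\mathsf E)=h(B\mid\mathsf E)+h(B'\mid B\sqcup\mathsf E).$$

### 5.2. Proof of part (1)

Let $N_1/N_2\cong\mathbb Z[Q]/\mathfrak p$, with $\tau_{\mathfrak p}\ge n^3$. It suffices to show that the walk on $H/N_2$ is non-Liouville. Work in that group, and let $z$ generate the module $N_1/N_2$.

By Corollary 2.2, $\mathfrak p$ has a Sidon subgroup $\Lambda\le Q$ of rank three. So there is $\kappa>0$, fixed for the rest of this proof, such that
$$h(B)\ge\kappa|B|\qquad\text{for every finite set }B\subset\Lambda.\tag{7}$$
The walk may spend very little time in $\Lambda$, so (7) does not apply directly to $R_t$. We use sprinkling, a device from percolation theory.

We may assume that the projection of $\mu$ to $Q$ dominates a positive multiple of the lazy simple random walk measure $\nu$ on $\Lambda$. Then the projected increment over $g$ steps can be written as $U+V$, where $V$ is the sum of the $\nu$-steps. Their number $m$ is binomial, and given $(U,m)$ the law of $V$ is $\nu^{*m}$. Since $\Lambda\cong\mathbb Z^3$,
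$$\mathbb E\|\nu^{*m}\|_2\le C\,\mathbb E(1+m)^{-3/4}\le Cg^{-3/4}.\tag{8}$$

Let $g_j$ be positive integers, to be chosen later. Define times $T_j$ and sets $I_j\subset[1,T_j]$ by
$$T_0=1,\quad I_0=\{1\},\qquad T_{j+1}=2T_j+g_j,\quad I_{j+1}=I_j\cup(T_j+g_j+I_j).$$
Let $W_j$ be the multiset $\{q_i:i\in I_j\text{ marked}\}$. Then $W_j\subset R_{T_j}$ and $|W_j|\le2^j$.

An *environment* is a random multiset $\mathsf E$ in $Q$, independent of the walk, whose law is invariant under translation by $\Lambda$. Its *intensity* is the sum of the expected multiplicities over a set of representatives of $Q/\Lambda$. Put
$$a_j(\eta)=\inf\{2^{-j}\,\mathbb E\,h(W_j\mid\mathsf E):\mathsf E\text{ has intensity at most }\eta\}.$$
This is non-increasing in $\eta$.

**Claim 1.** $a_0(\eta)\ge\alpha(\kappa-\eta)$.

Let $\Lambda_n$ be boxes in $\Lambda$, and let $D\subset Q$ be finite. By (7) and the properties of $h$,
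$$\kappa|\Lambda_n|\le h(\Lambda_n)\le|\mathsf E\cap(\Lambda_n+D)|+\sum_{x\in\Lambda_n}h\big(\{x\}\mid\mathsf E\cap(x+D)\big).$$
The set $\Lambda_n+D$ meets each coset of $\Lambda$ in at most $(1+o(1))|\Lambda_n|$ points. Take expectations, divide by $|\Lambda_n|$, let $n\to\infty$, and then let $D$ exhaust $Q$. This gives $\mathbb E\,h(\{0\}\mid\mathsf E)\ge\kappa-\eta$. Since $W_0=\{0\}$ with probability $\alpha$, the claim follows.

**Claim 2.** For every $v>0$,
$$a_{j+1}(\eta)\ge a_j(\eta+2^jv)-Cg_j^{-3/4}v^{-1/2},$$
where $C$ is the constant in (8).

Decompose the increment over the gap of length $g_j$ as $U+V$, and put $x=q_{T_j}+U$. Then
$$W_{j+1}=W_j\sqcup(x+V+W'),$$
where $W'$ is a copy of $W_j$ that is independent of the first $T_j+g_j$ steps. Let $\mathsf E$ have intensity at most $\eta$, and put $\mathsf E'=\mathsf E-x-V$. The chain rule gives
$$h(W_{j+1}\mid\mathsf E)=h(W_j\mid\mathsf E)+h\big(W'\mid\mathsf E'\sqcup(W_j-x-V)\big).\tag{9}$$
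The first term has expectation at least $2^ja_j(\eta)$.

For the second term, let $\Pi$ be an independent Poisson process on $\Lambda$ with mean $v$ at each site. For a multiset $\Xi$ in $\Lambda$, write
$$W[\Xi]=\bigsqcup_{y\in\Xi}(W_j-x-y).$$
Enlarging the conditioning multiset shows that the second term of (9) is at least
$$h\big(W'\mid\mathsf E'\sqcup W[\Pi\sqcup\{V\}]\big).\tag{10}$$

Condition on $(W_j,x,m)$. Because $V\in\Lambda$ and the law of $\mathsf E$ is $\Lambda$-invariant, the variables $V,\mathsf E',\Pi,W'$ are conditionally independent. With respect to the law of $\Pi$, the law of $\Pi\sqcup\{V\}$ has density
$$\frac1v\sum_{y\in\Lambda}\nu^{*m}(y)\,\Pi(y),$$
where $\Pi(y)$ is the multiplicity of $y$. This density has mean $1$ and variance $\|\nu^{*m}\|_2^2/v$.

The quantity (10) lies in $[0,2^j]$. By Cauchy–Schwarz and (8), replacing $\Pi\sqcup\{V\}$ by $\Pi$ therefore changes its expectation by at most $2^jCg_j^{-3/4}v^{-1/2}$.

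Finally, $\mathsf E'\sqcup W[\Pi]$ is independent of $W'$, has a $\Lambda$-invariant law, and has intensity at most $\eta+2^jv$. So the second term of (9) has expectation at least
$$2^j\big(a_j(\eta+2^jv)-Cg_j^{-3/4}v^{-1/2}\big).$$
Adding the two bounds and using the monotonicity of $a_j$ proves Claim 2.

Now choose
$$v_j=\epsilon\,2^{-11j/10},\qquad g_j=\lceil K2^{4j/5}\rceil.$$
First take $\epsilon$ so small that $\sum_j2^jv_j\le\kappa/2$. We have $g_j^{-3/4}v_j^{-1/2}\le K^{-3/4}\epsilon^{-1/2}2^{-j/20}$. So we can then take $K$ so large that the errors in Claim 2 sum to at most $\alpha\kappa/4$. The two claims give
$$a_j(0)\ge a_0(\kappa/2)-\alpha\kappa/4\ge\alpha\kappa/4\qquad\text{for all }j.$$
Since $\sum_jg_j2^{-j}<\infty$, we also have $T_j=O(2^j)$. By (6),
$$\operatorname{Ent}(X_{T_j})\ge\mathbb E\,h(W_j)\ge2^j\alpha\kappa/4.$$
The entropy is therefore not sublinear, and $\mu$ is not Liouville. ∎

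### 5.3. Proof of part (2)

This follows the approach of [EF], including their cautiousness argument.

Let $K\le N$ be the largest normal subgroup of $H$, contained in $N$, such that every bounded harmonic function factors through $H/K$. If $K=N$, we are done, because $Q$ is abelian.

Otherwise, pass to $H/K$. The centre of $N/K$ is a non-zero $\mathbb Z[Q]$-module, so it contains an element $z$ with prime annihilator $\mathfrak p$. This is a prime of $N$, so $\tau_{\mathfrak p}\le n^2\log n$. We first show that
$$\mathbb E\,h(R_t)=o(t).\tag{11}$$

Suppose $\tau_{\mathfrak p}=n^2\log n$. Then $Q$ acts on $z$ through an abelian group of rank two, on which the walk is recurrent. So the number $\rho_t$ of sites visited there satisfies $\mathbb E\rho_t=o(t)$. The sum $\zeta_t$ is determined by the total of the bits at each visited site. By concavity, $h(R_t)\le\rho_t\log_2(1+t/\rho_t)$, and Jensen's inequality gives (11).

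Suppose instead that $\tau_{\mathfrak p}\le n^2$. By Kingman's subadditive ergodic theorem, $h(R_t)/t$ converges almost surely and in mean to a constant $\gamma$. Fix $\epsilon>0$ and put $n=\lfloor\epsilon\sqrt t\rfloor$. By Donsker's theorem, the projected walk stays in $B_n$ up to time $t$ with probability bounded away from zero as $t\to\infty$.

On this event, and for large $t$, all possible values of $\zeta_t$ lie in $\{z\}[n,n^3]$. Proposition 2.3(1) then gives $h(R_t)\le C\epsilon^2t$, with $C$ independent of $\epsilon$. Hence $\gamma=0$, which proves (11).

Conditioning on the first step gives
$$\mathbb E\,h(R_{t+1})-\mathbb E\,h(R_t)=\alpha\,\mathbb E\,h(\{0\}\mid R_t).$$
The right side is non-increasing in $t$, so it tends to zero by (11). The quantity $h(\{0\}\mid R_t)$ is the Jensen–Shannon divergence between the laws of $\zeta_t$ and $z+\zeta_t$ given $\mathcal G$. By Pinsker's inequality, the total variation distance between the laws of $X_t$ and $zX_t$ tends to zero.

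For a bounded harmonic function $u$, we have $u(g)=\mathbb E\,u(gX_t)$. It follows that $u(gz)=u(g)$ for all $g$. The same argument applies to every conjugate of $z$, since all conjugates have annihilator $\mathfrak p$. Thus every bounded harmonic function factors through the quotient by the normal closure of $z$. This contradicts the maximality of $K$. ∎

## 6. Consequences and examples

**Proof of Corollary C.** (1) On a non-amenable group, no non-degenerate measure is Liouville. An amenable linear group satisfies $(*)$, and finite second moment implies finite entropy. Apply Theorem B.

(2) If $N$ is abelian, its primes are exactly the primes in its support. So Theorem B says that the walk is non-Liouville exactly when $\tau_N\ge n^3$. Apply Theorem A. Virtually nilpotent groups satisfy neither condition in the statement.

(3) The Følner function is a quasi-isometry invariant up to rescaling, so (2) gives the claim about the Liouville property. The Krull dimension of an infinite finitely generated metabelian group is the larger of $1$ and the dimension of the module $N$ [J, §2]. It equals $1$ for virtually nilpotent groups. Otherwise it equals $d+\varepsilon$, by the definition of $\tau_N$, and Theorem A recovers this number from the Følner function. ∎

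**All types occur in characteristic zero.** The group $\mathbb Z\wr\mathbb Z^d$ has $\varphi=n^d\log n$. The group
$$\mathbb Z[\tfrac12,x_1^{\pm1},\dots,x_{d-1}^{\pm1}]\rtimes\langle2,x_1,\dots,x_{d-1}\rangle$$
has $\varphi=n^d$.

**Hypersurfaces.** Let $f\in\mathbb Z[\mathbb Z^s]$ be irreducible with $\mathcal M(f)>1$, where $s\ge1$. The prime $(f)$ is non-toral of dimension $s$. So the group $(\mathbb Z[\mathbb Z^s]/(f))\rtimes\mathbb Z^s$ has $-\log p_{2t}\asymp t^{s/(s+2)}$, and its simple random walks are Liouville exactly when $s\le2$. The case $s=3$ is the family to which [EFR] reduced the stability problem. Taking $s=2$ and $f=1+x-y$ gives Baumslag's finitely presented torsion-free metabelian group, for which
$$\log\text{Føl}(n)\asymp n^2,\qquad-\log p_{2t}\asymp\sqrt t.$$

**The higher modules are needed.** Let $m\ge2$. Over $\mathbb F_p(x_1,\dots,x_m)$, consider the group generated by $\operatorname{diag}(x_1,\dots,x_m)$ and the elementary matrices $e_{i,i+1}(1)$. Here $Q=\mathbb Z$ and $N$ has finite exponent, so $\tau_{M_k}\le n^k$ for $k\le c=m-1$. The module $M_{m-1}$ contains the function
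$$(q_1,\dots,q_{m-1})\longmapsto e_{1m}\Big(\prod_i(x_i/x_{i+1})^{q_i}\Big),$$
which generates a free $\mathbb F_p[\mathbb Z^{m-1}]$-module. Thus $\varphi=n^{m-1}$. Every prime of $N$, however, has type at most $n$, so simple random walk is Liouville. In particular, Corollary C(2) does not extend to all linear groups.
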